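\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathfrak e}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\Li}{\operatorname{Li}_2}

\title{A sharp local limit theorem for the random assignment problem}
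\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mordant proved that the optimal cost \(C_n\) of the \(n\times n\)
assignment problem with independent uniform entries is asymptotically
normal. We prove that the density of the standardized cost has an explicit
Edgeworth expansion, with error \(O(n^{-1+\eps})\) in \(L^1\) and in
\(L^\infty\). This gives the exact rate \(n^{-1/2}\), with its constant, in
total variation and in Kolmogorov distance. We also determine the density
of \(C_n\) up to a factor \(1+o(1)\) at every point \(c>0\). Both results
hold for a class of cost laws containing the uniform and exponential laws.
The Berry--Esseen bound holds whenever the cost distribution function is
\(x+O(x^2)\) at zero.
\end{abstract}

\section{Introduction}

Let \((Y_{ij})_{1\le i,j\le n}\) be independent nonnegative costs with
distribution function \(F\), and let
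\[
 C_n=\min_{\pi}\sum_{i=1}^nY_{i,\pi(i)},
\]
the minimum being over permutations. For uniform costs on \([0,1]\),
Mordant \cite{Mordant} showed that \(\sqrt n\{C_n-\zeta(2)\}\) converges
weakly to a centered normal law with variance
\[
 \sigma^2=4\zeta(2)-4\zeta(3).
\]
We find the exact speed of this convergence, prove it for densities, and
describe the density outside the Gaussian window.

Write \(\bar F=1-F\). Call the cost law \emph{regular} if it has a density
\(f\) that is \(C^\infty\) on some interval \([0,x_0]\) and, for some \(K\),
\[
 f(0)=1,\qquad \bar F(x)\le e^{-x},\qquad f(x)\le Ke^{-x}\qquad(x\ge0).
\]
Put \(\vartheta=\{1+f'(0)\}/2\). The uniform law is regular with
\(\vartheta=1/2\), and the exponential law is regular with \(\vartheta=0\).
Let \(\varphi\) be the standard normal density, and define
\begin{align*}
 \gamma&=24\zeta(2)-48\zeta(3)+18\zeta(4)+48\zeta(5)-24\zeta(2)\zeta(3)
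 =3.578\ldots,\\
 \mathsf P(x)&=\frac{\gamma}{6\sigma^3}(x^3-3x)
 -\frac{1+4\vartheta\zeta(3)}{\sigma}\,x.
\end{align*}

\begin{theorem}\label{thm:local}
For a regular cost law, let \(\varphi_n\) be the density of
\(\sqrt n\{C_n-\zeta(2)\}/\sigma\). For every \(\eps>0\),
\[
 \varphi_n=\Bigl(1+\frac{\mathsf P}{\sqrt n}\Bigr)\varphi+O(n^{-1+\eps})
 \qquad\text{in }L^1(\R)\text{ and in }L^\infty(\R).
\]
In particular, the total-variation distance to the standard normal law is
asymptotic to \((2\sqrt n)^{-1}\int|\mathsf P|\varphi\), and the Kolmogorov
distance to \(n^{-1/2}\sup_x|\int_{-\infty}^x\mathsf P\varphi|\).
\end{theorem}

\begin{theorem}\label{thm:global}
For a regular cost law, the density \(p_n\) of \(C_n\) satisfies
\begin{align}
 p_n(c)&=\{1+o(1)\}\,\sqrt n\,\mathcal A(c)\,e^{-nI(c)},&&c>1/4,
 \label{eq:above}\\
 p_n(c)&=\{1+o(1)\}\,nc^{n-1}e^{2\vartheta c}\,\frac{1+\sqrt{1-4c}}2,
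 &&0<c\le1/4.\label{eq:below}
\end{align}
The first estimate is uniform on compact subsets of \((1/4,\infty)\), and
the second is uniform on \((0,1/4]\). The function \(I\) is real analytic,
does not depend on the cost law, and has \(I''>0\). The function
\(\mathcal A\) is positive and continuous, and depends on the cost law only
through \(\vartheta\). At \(c=\zeta(2)\) one has \(I=I'=0\),
\(I''=\sigma^{-2}\) and \(\mathcal A=(2\pi\sigma^2)^{-1/2}\).
\end{theorem}

For example, \(\varphi_n(x)/\varphi(x)\to1\) uniformly for
\(x=o(n^{1/6})\). The function \(I\) is obtained from the system
\eqref{eq:ode} below. We have no closed form for it, and we do not describe
the transition as \(c\downarrow1/4\) with \(n\).

At the level of distribution functions, neither a density nor a tail
condition is needed.

\begin{theorem}\label{thm:rough}
If \(F(x)=x+O(x^2)\) as \(x\downarrow0\), then
\[
 \sup_x\Bigl|\Pp\bigl(\sqrt n\{C_n-\zeta(2)\}\le\sigma x\bigr)
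 -\int_{-\infty}^x\varphi\Bigr|=O(n^{-1/2}).
\]
If \(F(x)=x+(\vartheta-\frac12)x^2+o(x^2)\) for some \(\vartheta\in\R\),
the difference inside the absolute value is
\(n^{-1/2}\int_{-\infty}^x\mathsf P\varphi+o(n^{-1/2})\), uniformly in \(x\).
\end{theorem}

\subsection{AI disclosure}

This paper was written by an AI system. The proofs have not been checked by
computer, and no simulations were run.

\subsection{History of the problem}

The limit \(\zeta(2)\) was predicted by M\'ezard and Parisi \cite{MP} and
established by Aldous \cite{Aldous}. For exponential costs the mean is known
exactly \cite{LW,NPS}, and W\"astlund showed that the variance is asymptotic
to \(\sigma^2/n\) \cite{W10}. Concentration bounds go back to Talagrand
\cite{Talagrand}, and Cao obtained a central limit theorem for a diluted
problem \cite{Cao}. Mordant's proof \cite{Mordant} rests on an exact density
for a shortest-path dual solution and on a triangular form of its tree
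determinant. These two identities are our starting point; we do not use his
limit theorem.

Several of the quantities above had been predicted. The term
\(1+4\vartheta\zeta(3)\) agrees with replica computations of the finite-size
correction to the mean \cite{PR,CDMS}. W\"astlund \cite{W26} gave a recursion
for the moment generating function in the exponential model, and reported
\(\gamma/n^2\) as the outcome of a preliminary calculation of the third
cumulant. Remark~\ref{rem:cumulant} confirms that value. For matching on the
complete graph, Malatesta, Parisi and Sicuro \cite{MPS} derived a
large-deviation function nonrigorously from a reweighted cavity equation.
Our system \eqref{eq:ode} is a differential form of the bipartite version of
their equation. The threshold \(1/4\) corresponds to the threshold \(4\) for
planted matching, studied by Moharrami, Moore and Xu \cite{MMX} through a
count of alternating cycles and a system of differential equations. Our
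proof of \eqref{eq:below} sharpens that kind of count.

\subsection{Proof outline and strategy}

For exponential costs, a change of clock turns Mordant's dual solution into
\(n\) independent pairs of random variables. This is
Section~\ref{sec:chart}.

To reach an arbitrary level \(c>1/4\), we tilt by \(e^{tnC_n}\), as in
\cite{BR}. Section~\ref{sec:profile} shows that the empirical profile of the
tilted potentials nearly solves a polynomial differential equation in
\(\R^3\). For \(-4<t<1\), this equation has exactly one admissible
nonconstant orbit, which is nondegenerate. The profile therefore stays
within \(O(n^{-1/2})\) of it in a weighted norm.

The orbit defines a product reference law. Section~\ref{sec:reference} shows
that the log-likelihood ratio is tight under both laws, which gives
\(\E e^{tnC_n}\) up to a factor \(1+o(1)\). This is a form of Laplace's
method \cite{Bolthausen} in which tightness replaces exponential moment
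bounds.

Section~\ref{sec:transfer} passes to other cost laws by a monotone coupling.
It also shows that dilating the potentials smooths the law of \(C_n\) on the
scale \(n^{-1/2}\). Section~\ref{sec:completion} concludes by Fourier
inversion.

Throughout, \(t=t_n\) is a sequence converging in \((-4,1)\), and
\(\lambda=-t\). All estimates are thus locally uniform in \(t\). Constants
\(K\) may change from line to line. A quantity is \emph{negligible} if it is
\(O(\exp(-n^\delta))\) for some \(\delta>0\). An event holds \emph{with
overwhelming probability} (w.o.p.) if its complement has negligible
probability.

\section{The dual chart and a sample of independent pairs}\label{sec:chart}

\subsection{The exact density}

Suppose that the costs have a density \(f\). Relabel the columns so that the
diagonal is optimal, and put \(d_i=Y_{ii}\). Choose a uniform root \(o\). Let
\(-y_i\) be the length of a shortest path from \(i\) to \(o\) for the arc
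lengths \(Y_{ij}-d_i\), and set
\[
 x_i=y_i-d_i,\qquad \theta_{ij}=y_j-x_i,\qquad
 k_i=\#\{j:y_j>x_i\},\qquad H=\sum_{i,j}(\theta_{ij})_+ .
\]
We call the \(x_i\) \emph{row points} and the \(y_j\) \emph{column points},
and regard them modulo a common translation. One has
\(Y_{ij}\ge\theta_{ij}\). Almost surely, equality holds exactly on the union
\(\bar T\) of the diagonal and a spanning tree \(T\) directed toward \(o\).

\begin{lemma}[Mordant's chart]\label{lem:chart}
The density of \((x,y,T)\) is
\[
 (n-1)!\prod_{e\in\bar T}f(\theta_e)\prod_{e\notin\bar T}\bar F(\theta_e).
\]
If \(x_i<y_i\) for all \(i\), the number of rooted trees \(T\) with
\(\theta_e>0\) on \(T\) is \(n^{-1}\prod_ik_i\).
\end{lemma}

\begin{proof}
Fix \(d\), \(o\) and \(T\), and take \(y_o=0\). By \cite[Lemma~2.1]{Mordant},
the matrices with optimal diagonal \(d\) and tree \(T\) are parametrized, up
to a null set and with unit Jacobian, by \(y\) and
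\((Y_e)_{e\notin\bar T}\), subject to \(\theta_e>0\) on \(T\) and
\(Y_e>(\theta_e)_+\) off \(\bar T\). That lemma is stated on the unit cube
and extends to the orthant by scaling. Integrate the free entries, and
multiply by \(n!\) for the relabeling and by \(1/n\) for the root.

The count is the calculation in \cite[Lemma~5.2]{Mordant}. Order the \(y_j\)
decreasingly, so that \(k_i\ge i\). Adding the all-ones matrix to the
Laplacian of \(\{\theta_{ij}>0\}\) gives the upper triangular matrix
\((k_i\1_{\{i=j\}}+\1_{\{j>k_i\}})\). By the matrix-tree theorem, its
determinant is \(n\) times the number of rooted trees.
\end{proof}

For exponential costs, \((x,y)\) therefore has density proportional to
\begin{equation}\label{eq:expdensity}
 e^{-H}\prod_ik_i\1_{\{x_i<y_i\}},
\end{equation}
and \(T\) is conditionally uniform on the trees just counted. The costs are
exponential from here until Section~\ref{sec:transfer}.

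\subsection{A change of clock}

Let \((S_i,R_i)\), \(1\le i\le n\), be independent with density
\(e^{-R}\1_{\{0<S<R\}}\). Put
\[
 N(\tau)=\#\{i:S_i\le\tau\},\quad M(\tau)=\#\{i:R_i\le\tau\},\quad
 \hat\mu_n=N/n,\quad \hat z_n=M/N,
\]
with \(0/0=0\). Define also \(\Lambda(u)=\sum_j(y_j-u)_+\).

\begin{proposition}[Independent pairs]\label{prop:pairs}
The potentials and the pairs can be coupled so that
\(\Lambda(y_i)=S_i-S_{\min}\) and \(\Lambda(x_i)=R_i-S_{\min}\), where
\(S_{\min}=\min_iS_i\) is exponential with rate \(n\) and independent of the
potentials. In this coupling,
\begin{equation}\label{eq:Cplus}
 C_n^+:=C_n+S_{\min}=\int_0^\infty\{1-\hat z_n(\tau)\}\dd\tau .
\end{equation}
\end{proposition}

\begin{proof}
Put \(S_i'=\Lambda(y_i)\) and \(R_i'=\Lambda(x_i)\). Then \(\min S_i'=0\) and
\(H=\sum R_i'\). The map \(y\mapsto S'\) multiplies the \(k\)-th gap from the
top by \(k\), so it has constant Jacobian. Given \(y\), we have
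\(|\partial R_i'/\partial x_i|=k_i\). Thus \eqref{eq:expdensity} becomes a
multiple of \(\prod_ie^{-R_i'}\1_{\{S_i'<R_i'\}}\). Subtracting \(S_{\min}\)
from the independent pairs gives this density times \(e^{-nS_{\min}}\), which
proves the first assertion. Finally,
\(d_i=\int_{S_i}^{R_i}\dd\tau/N(\tau)\); sum over \(i\).
\end{proof}

\subsection{Scale and shape}

Write \((x,y)=H\omega\) and call \(\omega\) the \emph{shape}. Since
\(nC_n=\sum_{i,j}\theta_{ij}\),
\[
 nC_n=\rho(\omega)H,\qquad 0<\rho(\omega)\le1.
\]
By homogeneity of \eqref{eq:expdensity}, \(H\) has the gamma law with
parameter \(2n-1\) and is independent of \((\omega,T)\). Hence
\(Z_n(t)=\E e^{tnC_n}\) is finite for \(t<1\). Let \(\Pp_t\) be the law
tilted by \(e^{tnC_n^+}\); its normalizing constant is \(Z_n(t)/(1-t)\).
Under \(\Pp_t\), given \((\omega,T)\), the variable \(H\) has the gamma
density \(\Gamma_\omega\) with parameter \(2n-1\) and rate
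\(1-t\rho(\omega)\in[K^{-1},K]\).

\section{The tilted potential profile}\label{sec:profile}

\subsection{An approximate differential equation}

We work under \(\Pp_t\). Multiply all points by \(n\), and put the
\(\lceil n/2\rceil\)-th largest column point at the origin. Let \(\cD\) be
the diameter of this rescaled configuration. Let \(n\mu_n(u)\) and
\(n\kappa_n(u)\) be the numbers of column and row points above \(u\), and set
\[
 \eta_n=\mu_n-\kappa_n,\qquad s_n=\mu_n+\kappa_n,\qquad
 \Omega_n=\mu_n(1-\kappa_n)+\lambda\eta_n .
\]
Since \(0\le\eta_n\le\mu_n(1-\kappa_n)\) and \(\lambda>-1\),
\begin{equation}\label{eq:Omega}
 \Omega_n\asymp\mu_n(1-\kappa_n)\asymp s_n(2-s_n).
\end{equation}
The tilted density has two simple conditional laws.

First, \(H-tnC_n=n\int\Omega_n\). Given the order of the \(2n\) points, the
gaps are therefore independent exponentials with rates \(n\Omega_n\). The
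\(l\)-th rate is of order \(\min\{l,2n-l\}\), so
\begin{equation}\label{eq:diam}
 \E_te^{\cD/K}\le n^K .
\end{equation}

Second, given the column points, the row points are independent. Each has
density proportional to \(\mu_n\pi_n\) below its own column point, where
\(\pi_n(u)=\exp(\lambda u-\int_u^\infty\mu_n)\). Equivalently, it moves
downward from its column point and stops at the rate
\[
 a_n=\mu_nw_n,\qquad\text{where}\quad
 w_n(u)=\frac{\pi_n(u)}{\int_{-\infty}^u\mu_n\pi_n},\qquad
 w_n'=w_n(\mu_n+\lambda-a_n).
\]
Integrating \(\pi_n'=(\mu_n+\lambda)\pi_n\) gives \(a_n=\mu_n+\lambda q\)
with \(q=\mu_n(u)\int_{-\infty}^u\pi_n/\int_{-\infty}^u\mu_n\pi_n\in[0,1]\).
Thus, with \(v_n=\eta_n/\mu_n\), the profile \(X_n=(\mu_n,v_n,a_n)\) takes
values in the compact set
\[
 \cK=\{(\mu,v,a):\ \mu,v\in[0,1],\ a\ge0,\
 a=\mu+\lambda q\text{ for some }q\in[0,1]\}.
\]

For a point of \(\cK\), define \(\eta=\mu v\), \(z=1-v\), \(\kappa=\mu z\),
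\(w=a/\mu\), and \(s,\Omega\) as above. The two conditional laws suggest the
equations \(s'=-\Omega\), \(\kappa'=-a\eta\) and \(w'=w(\mu+\lambda-a)\). In
the coordinates \((\mu,v,a)\) they read
\begin{equation}\label{eq:ode}
 \begin{gathered}
 \mu'=-b\mu,\qquad v'=(a+b)v-b,\qquad a'=a(\mu+\lambda-a-b),\\
 \text{where}\quad b=1-\mu+v(\mu+\lambda-a).
 \end{gathered}
\end{equation}
Let \(\Phi_h\) be the flow of \eqref{eq:ode}. Fix a small \(\delta>0\), and
let \(J\) be the least integer with \(\mu_n(J)\le n^{\delta-1}\).

\begin{lemma}[Local errors]\label{lem:noise}
There are random variables \(\err_j\ge0\) such that, w.o.p.,
\(J\ge K^{-1}\log n\) and, for all integers \(j<J\) and \(0\le h\le1\),
\begin{equation}\label{eq:local-error}
 |X_n(j+h)-\Phi_hX_n(j)|
 +\Bigl|\log\frac{\mu_n(j+h)}{\mu_n(j)}+\int_j^{j+h}b(X_n)\Bigr|\le\err_j .
\end{equation}
They satisfy \(\E_t[n\mu_n(j)\err_j^2;\,j<J]\le K\min\{1,e^{j/K}\}\). For
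every \(\eps>0\), w.o.p.\ \(n\mu_n(j)\err_j^2\le n^\eps\) for all \(j<J\).
\end{lemma}

\begin{proof}
Let \(\err_j=KE_j/\mu_n(j)\), where \(E_j\) is the supremum over
\(u\in[j,j+1]\) of
\[
 \Bigl|s_n(j)-s_n(u)-\int_j^u\Omega_n\Bigr|
 +\Bigl|\kappa_n(j)-\kappa_n(u)-\int_j^ua_n\eta_n\Bigr|.
\]
Given the order, the first expression is an increment of a martingale running
away from the origin, apart from a jump \(1/n\) at the origin itself. Given
the column points, the second is an increment of a martingale running
downward. Both have jumps \(1/n\), at rate at most \(Kn\mu_n(1-\kappa_n)\).
On \([j,j+1]\) this rate is at most \(Kn\mu_n(j)\) if \(j\ge0\), and at most
\(Kn\{2-s_n(j+1)\}\) if \(j<0\). In each case the bound is known when the
martingale enters the interval. By \eqref{eq:Omega},
\(\E_t\{2-s_n(u)\}\le Ke^{u/K}\) for \(u\le0\). Doob's inequality now gives
the moment bound. Freedman's inequality and a union bound give the last
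assertion, because \(E_j=0\) for \(|j|>\cD+1\) and \eqref{eq:diam} holds. In
particular, \(\max_{j<J}\err_j\le n^{-\delta/4}\) w.o.p.

On \([j,j+1]\), the variables \(\mu_n/\mu_n(j)\), \(\eta_n/\mu_n(j)\) and
\(\mu_n(j)w_n\) are bounded, the last because \(w_n'\le5w_n\). Up to an error
\(O(E_j/\mu_n(j))\), they solve the integrated form of a polynomial system
with bounded coefficients. The drift of the first is at most \(K\) times its
value in modulus, so that variable stays above \(1/K\). This gives the lower
bound on \(J\). Gronwall's inequality and the smooth change back to
\((\mu,v,a)\) give \eqref{eq:local-error}.
\end{proof}

\subsection{The connecting orbit}

The system has equilibria \(X_-=(1,0,1+\lambda)\) and \(X_+=(0,1,0)\), with
eigenvalues
\begin{equation}\label{eq:eigen}
 1,\ 1+\lambda,\ -(1+\lambda)\quad\text{at }X_-,\qquad
 -1,\ -(1+\lambda),\ 1+\lambda\quad\text{at }X_+ .
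\end{equation}
Put \(r=b-\lambda v=1-\mu-v(a-\mu)\). Differentiation gives
\begin{equation}\label{eq:br}
 r'=ar,\qquad b'=b(a+b-r-\lambda).
\end{equation}
The next lemma is where the threshold \(\lambda=4\) enters.

\begin{lemma}[Complete orbits]\label{lem:complete}
A solution of \eqref{eq:ode} that stays in \(\cK\) for all \(u\in\R\) either
equals \(X_-\) or \(X_+\), or tends to \(X_\pm\) as \(u\to\pm\infty\).
\end{lemma}

\begin{proof}
Since \(-s'\asymp s(2-s)\), either \(s\equiv2\), or \(s\equiv0\), or \(s\)
decreases from \(2\) to \(0\). In the third case the limit sets consist of
orbits of the first two kinds, so it suffices to identify those.

If \(s\equiv2\), then \(\mu=1\), \(v=0\) and \(a'=a(1+\lambda-a)\). As \(a\)
stays between \(1\) and \(1+\lambda\) for all negative times,
\(a\equiv1+\lambda\).

If \(s\equiv0\), then \(\mu=0\) and \(r=1-av\). If \(r\) vanished somewhere,
it would vanish identically, and then
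\[
 v'=1-\lambda v(1-v)\ge1-\lambda_+/4>0,
\]
which is impossible. The same applies to limits of translates, so \(|r|\) is
bounded away from zero. By \eqref{eq:br}, \(\int_\R a<\infty\). Hence
\(a\to0\) and \(r\to1\) at both ends, and \eqref{eq:br} forces \(a\equiv0\).
Finally \(z'=(1+\lambda v)z\), and boundedness gives \(z\equiv0\).
\end{proof}

\begin{lemma}[Uniqueness and nondegeneracy]\label{lem:unique}
There is exactly one solution \(X=(\mu,v,a):\R\to\cK\) with \(\mu(0)=1/2\).
Let \(\dot X\) solve the linearized equation along \(X\), with
\(\dot\mu(0)=0\). If \(\dot X\) is bounded at \(-\infty\) and is
\(O(e^{\alpha(1+\lambda)u})\) at \(+\infty\) for some \(\alpha<1\), then
\(\dot X=0\).
\end{lemma}

\begin{proof}
For existence, fix \(t\), choose for each \(n\) an outcome on which the
conclusions of Lemma~\ref{lem:noise} hold, and take a locally uniform
subsequential limit of \(X_n\). By Lemma~\ref{lem:complete}, any solution as
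in the statement connects \(X_-\) to \(X_+\). Along it \(a\), \(b\) and \(r\)
cannot change sign, so they are positive. Also \(v>0\), since \(v'=-b<0\) at
a zero of \(v\). By \eqref{eq:eigen} and the exponential dichotomies at the
two ends, a solution \(\dot X\) as in the statement decays exponentially at
both ends.

Suppose that \(\lambda=0\). Then \(a=\mu\), \(\mu'=-\mu(1-\mu)\) and
\(v'=v-1+\mu\), which gives uniqueness. The linearized equation gives
\((\dot a-\dot\mu)'=-(\dot a-\dot\mu)\), so \(\dot a=\dot\mu\). Then
\(\dot\mu'=(2\mu-1)\dot\mu\) gives \(\dot\mu=0\), and \(\dot v'=\dot v\)
gives \(\dot v=0\).

Suppose that \(\lambda\ne0\), so that \((\mu,b,r)\) determines \(X\). Use
\(\xi=-\log\mu\in(0,\infty)\) as time:
\[
 \frac{\dd b}{\dd\xi}=a+b-r-\lambda,\qquad \frac{\dd r}{\dd\xi}=\frac{ar}b .
\]
Take two connecting orbits, indexed by \(1\) and \(2\), and write \(\Delta\)
for their difference at the same \(\xi\). From \(1-\mu-r=v(a-\mu)\) and
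\(\lambda v=b-r\) we obtain
\[
 \Delta a=-\frac{q_1\Delta b+(1-q_1)\Delta r}{v_2},\qquad
 q_1=\frac{a_1-\mu}\lambda\in[0,1].
\]
Consequently
\begin{equation}\label{eq:competitive}
 \begin{aligned}
 \frac{\dd\Delta b}{\dd\xi}
 &=\Bigl(1-\frac{q_1}{v_2}\Bigr)\Delta b
   -\Bigl(1+\frac{1-q_1}{v_2}\Bigr)\Delta r,\\
 \frac{\dd\Delta r}{\dd\xi}
 &=-\Bigl(\frac{r_1q_1}{b_1v_2}+\frac{a_2r_2}{b_1b_2}\Bigr)\Delta b
   +\Bigl(\frac{a_2}{b_1}-\frac{r_1(1-q_1)}{b_1v_2}\Bigr)\Delta r.
 \end{aligned}
\end{equation}
Both off-diagonal coefficients are negative, and \(\Delta b\to0\) at both
ends. Suppose that \((\Delta b,\Delta r)\ne0\) at some time. Up to sign there
are two cases.

If \(\Delta b\ge0\ge\Delta r\), then \(\Delta b>0>\Delta r\) at all later
times. As \(\xi\to\infty\), we have \(q_1\to0\) and \(v_2\to1\). Thus
\(\Delta b\) is eventually increasing and cannot tend to zero.

If \(\Delta b,\Delta r\ge0\), then both are positive at all earlier times. As
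\(\xi\downarrow0\), we have \(q_1\to1\) and \(v_2\to0\). Thus \(\Delta b\) is
decreasing near \(\xi=0\) and cannot tend to zero there. This proves
uniqueness.

The pair \((\dot b-b'\dot\mu/\mu',\ \dot r-r'\dot\mu/\mu')\) solves
\eqref{eq:competitive} with the two orbits equal. Its first coordinate is
\(\dot b+(a+b-r-\lambda)\dot\mu/\mu\). This tends to zero at \(-\infty\). It
also does so at \(+\infty\), where \(a+b-r-\lambda\to0\) and
\(\dot\mu/\mu=-\int_0^u\dot b\) is bounded. By the argument just given, the
pair vanishes. Evaluating at \(u=0\) gives \(\dot X(0)=0\).
\end{proof}

\subsection{Stability}

Let \(\beta\ge0\) be small, and define
\[
 W(u)=e^{(1/2+\delta)(1+\lambda)u}\quad(u\ge0),\qquad
 W(u)=e^{\beta u}\quad(u\le0).
\]
For an integer \(J\ge L\), call \(\tilde X:(-\infty,J]\to\cK\) an
\emph{\(L\)-approximate orbit} if \(\tilde s\) is nonincreasing,
\(|\tilde\mu(0)-1/2|\le1/L\), and, for all integers \(j<J\),
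\[
 \tilde\err_j:=\sup_{0\le h\le1}|\tilde X(j+h)-\Phi_h\tilde X(j)|\le1/L .
\]

\begin{lemma}[Approximate orbits]\label{lem:stability}
\begin{enumerate}
\item[(a)] The orbit \(X\) is continuous in \(t\) for the supremum norm.
Given \(\eps>0\), if \(L\) is large, then every \(L\)-approximate orbit is
within \(\eps\) of \(X\) on \((-\infty,J-L]\).
\item[(b)] There are \(K\) and \(L\) such that every \(L\)-approximate orbit
that equals \(X_-\) near \(-\infty\) satisfies
\[
 \sup_{u\le J}\frac{|\tilde X-X|}W
 \le K\Bigl\{\sup_{j<J}\frac{\tilde\err_j}{W(j)}
 +|\tilde\mu(0)-\tfrac12|+\frac1{W(J)}\Bigr\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take a sequence of approximate orbits \(\tilde X_k\) with \(L_k\to\infty\)
and convergent parameters. By Lemma~\ref{lem:unique}, they converge locally
uniformly to the connecting orbit of the limiting parameter. If
\(u_k\to\pm\infty\) and \(J_k-u_k\to\infty\), every limit of
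\(\tilde X_k(u_k+\cdot)\) is a complete orbit. It has \(s\equiv0\) or
\(s\equiv2\), respectively, by monotonicity, so it equals \(X_\pm\). This
applies in particular to the exact orbits, and (a) follows.

Suppose that (b) fails for \(\tilde X_k\) with \(K=L=k\). Let \(V_k\) be the
difference between \(\tilde X_k\) and the connecting orbit with the same
parameter. Then \(B_k=\sup|V_k|/W\) is finite. Choose \(u_k\) with
\(|V_k(u_k)|\ge B_kW(u_k)/2\). Since \(V_k\) is bounded and
\(B_kW(J_k)\to\infty\), we have \(J_k-u_k\to\infty\). By (a), for \(j-u_k\)
bounded and \(0\le h\le1\),
\[
 V_k(j+h)=\{D\Phi_h(X(j))+o(1)\}V_k(j)+o(B_kW(j)).
\]
A subsequence of \(V_k(u_k+\cdot)/(B_kW(u_k))\) therefore converges to a
nonzero solution of a linearized equation. If \(u_k\) is bounded, this
contradicts Lemma~\ref{lem:unique}. If \(u_k\to\pm\infty\), the limit solves
the constant-coefficient equation at \(X_\pm\). It is bounded on all of
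\(\R\) by \(e^{(1/2+\delta)(1+\lambda)u}\) or by \(e^{\beta u}\),
respectively. Neither exponent occurs in \eqref{eq:eigen}, so this is also
impossible.
\end{proof}

We next show that \(X\) is analytic in \(t\). We use Palmer's theorem
\cite[Lemma~4.2]{Palmer}: if a continuous matrix function \(A(u)\) has
hyperbolic limits at \(\pm\infty\), then \(\dd/\dd u-A\) is Fredholm from
\(C^1_b\) to \(C^0_b\), with index equal to the unstable dimension at
\(-\infty\) minus that at \(+\infty\). For the linearization of
\eqref{eq:ode} the index is \(1\). Adjoining the condition \(\mu(0)=1/2\)
gives an operator of index zero, which is invertible by
Lemma~\ref{lem:unique}. The same holds with a weight \(e^{\eps|u|}\) for
small \(\eps\).

Subtract from \(X\) a smooth interpolation between \(X_-\) and \(X_+\). The
analytic implicit function theorem then gives an analytic branch of solutions
in the weighted space. By Lemma~\ref{lem:stability}(a) and local uniqueness
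in the unweighted space, this branch is \(X\). In particular,
\[
 c(t):=\int_\R\eta(u)\dd u>0
\]
is real analytic on \((-4,1)\). Exponential convergence in \eqref{eq:ode},
together with \(z'=bz-av\), also gives
\begin{equation}\label{eq:tails}
 \mu\asymp e^{-(1+\lambda)u},\qquad a\asymp e^{-u},\qquad z+|z'|\le Ka
 \qquad(u\ge0).
\end{equation}

\subsection{Consequences for the potentials}

Define \(U\) by \(\mu(U)=n^{3\delta-1}\). Note that
\(n^{-1/2}W(U)\asymp n^{-\delta/2-3\delta^2}\).

\begin{proposition}[Profile estimates]\label{prop:profile}
There is a random variable \(\Xi\) such that, w.o.p.,
\begin{align}
 |X_n-X|&\le\Xi n^{-1/2}W&&\text{on }(-\infty,U],\label{eq:abs}\\
 |\log(\mu_n/\mu)|+|\log(a_n/a)|&\le\Xi n^{-1/2}W&&\text{on }[0,U].
 \label{eq:rel}
\end{align}
If \(\beta>0\) is small, then \(\Xi=O_\Pp(1)\). If \(\beta=0\), then
\(\Xi\le n^\eps\) w.o.p.\ for every \(\eps>0\).
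\end{proposition}

\begin{proof}
By \eqref{eq:local-error} and Lemma~\ref{lem:stability}(a), for every
\(\eps>0\), w.o.p.
\[
 |\log\mu_n(j)+(1+\lambda)j|\le\eps j+K_\eps\qquad(0\le j\le J).
\]
Take \(\eps\) small. Since \((1/2+\delta)(1-\delta)>1/2\), we get \(J>U\),
\(W(J)\ge\sqrt n\), and \(\mu_n(j)W(j)^2\ge e^{j/K}/K\) for \(0\le j\le J\).
Put \(\Xi=K\{1+\sqrt n\sup_{j<J}\err_j/W(j)\}\). The claims about \(\Xi\)
follow from Lemma~\ref{lem:noise}; for tightness, bound the square of the
supremum by the sum of the squares. Lemma~\ref{lem:stability}(b) gives
\eqref{eq:abs}. For \eqref{eq:rel}, sum the second term of
\eqref{eq:local-error} from \(0\), integrate
\((\log w_n)'=\mu_n+\lambda-a_n\), and use \eqref{eq:abs}.
\end{proof}

Let \(Y\) have tail function \(\mu\), and let
\(\Pp(D>d\mid Y)=\exp(-\int_{Y-d}^Ya)\). Then \(D\) has an exponential tail,
and \(m_k(t)=\E D^k\) is continuous in \(t\). The equation
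\(\eta'=a\eta+\mu'\) shows that \(\Pp(Y-D\le u<Y)=\eta(u)\). Hence \(m_1=c\).

\begin{lemma}[Moments of the selected costs]\label{lem:moments}
For every \(\eps>0\), the event
\[
 \cG=\Bigl\{\cD\le n^\eps,\quad
 \Bigl|\frac1n\sum_i(nd_i)^k-m_k(t)\Bigr|\le n^{-1/2+\eps}
 \text{ for }k=1,2\Bigr\}
\]
holds w.o.p.\ under \(\Pp_t\).
\end{lemma}

\begin{proof}
Take \(\beta=0\) and \(L=n^{\eps'}\), with \(\eps'\) much smaller than
\(\eps\) and \(\delta\). W.o.p.\ \(\cD\le L\) and \(\Xi\le L\), so we may
truncate \(nd_i\) at \(L\). Given the column points, the truncated \(k\)-th
moment for a column point at \(y\) is
\[
 h_n(y)=\int_0^Lk\,l^{k-1}\exp\Bigl(-\int_{y-l}^ya_n\Bigr)\dd l .
\]
Define \(h\) in the same way from \(a\). Then \(h\) is \(KL^2\)-Lipschitz,
and \(|h_n-h|\le L^4n^{-1/2}W\) below \(U\). By \eqref{eq:rel}, the average
of \(W\) over the column points below \(U\) is bounded, and the others form a
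fraction \(O(n^{3\delta-1})\). Also \(\int|\mu_n-\mu|\le KL^2n^{-1/2}\). The
average of \(h_n\) over the column points is therefore
\(m_k(t)+O(L^4n^{-1/2})\). Hoeffding's inequality for the conditionally
independent rows completes the proof.
\end{proof}

\section{A product reference law}\label{sec:reference}

\subsection{The exact likelihood ratio}

Put \(\tau(u)=\int_u^\infty\mu\). A hat on a function of the orbit means that
it is read as a function of \(\tau\). Thus \(\hat\mu\) is a distribution
function on \((0,\infty)\), with density \(\hat b\). With
\(\nu=1/(1+\lambda)>1/5\), \eqref{eq:tails} gives \(\hat\mu\asymp\tau\),
\(\hat a\asymp\tau^\nu\) and \(\hat z=O(\tau^\nu)\) for \(\tau\le1\).

Under \(\Q_t\), let the pairs \((S_i,R_i)\) be independent with density
\begin{equation}\label{eq:Q}
 \hat b(S)\,\hat w(R)\exp\Bigl(-\int_S^R\hat w\Bigr)\1_{\{0<S<R\}} .
\end{equation}
Then \(S\) and \(R\) have distribution functions \(\hat\mu\) and
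\(\hat\kappa\), because \(\hat\kappa'=\hat w(\hat\mu-\hat\kappa)\). Given
\(N(\tau)\), the count \(M(\tau)\) is thus binomial with success probability
\(\hat z(\tau)\). Define
\[
 g(S,R)=\int_0^\infty
 \frac{\hat z\1_{\{S\le\tau\}}-\1_{\{R\le\tau\}}}{\hat\mu}\dd\tau,\qquad
 \cR_n=n\int_0^\infty\Bigl(\frac{\hat\mu_n}{\hat\mu}-1\Bigr)
 (\hat z_n-\hat z)\dd\tau .
\]
Since \(n^{-1}\sum_ig(S_i,R_i)=-\int(\hat z_n-\hat z)\hat\mu_n/\hat\mu\) and
\(c(t)=\int(1-\hat z)\), formula \eqref{eq:Cplus} becomes
\begin{equation}\label{eq:decomp}
 nC_n^+=nc(t)+\sum_ig(S_i,R_i)+\cR_n .
\end{equation}
By \eqref{eq:br} and the equation for \(w\), the logarithm of \eqref{eq:Q}
has partial derivatives \(-t\hat z(S)/\hat\mu(S)\) and \(-1+t/\hat\mu(R)\).
These are the partial derivatives of \(tg-R\). Hence \eqref{eq:Q} is
proportional to \(e^{tg-R}\), and there is a number \(\psi(t)\) such that
\begin{equation}\label{eq:ratio}
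 e^{tnC_n^+}\dd\Pp=e^{n\psi(t)}e^{t\cR_n}\dd\Q_t .
\end{equation}

\subsection{Tightness and normalization}

\begin{lemma}[The remainder]\label{lem:tight}
Under \(\Q_t\), the remainder \(\cR_n\) converges in law to a finite variable
\(\cR_\infty\) whose law depends only on \(\lim t_n\). Under \(\Pp_t\), it is
tight.
\end{lemma}

\begin{proof}
Under \(\Q_t\), we have
\(\E(\hat z_n-\hat z)^2\le\hat z\,\E(N\vee1)^{-1}\le2\hat z/(n\hat\mu)\). The
integrand of \(\cR_n\), including the factor \(n\), therefore has \(L^1\)
norm at most \(\{2\hat z(1-\hat\mu)\}^{1/2}/\hat\mu\). This is integrable at
\(0\) and at \(\infty\), uniformly in \(n\). On compact subintervals of
\((0,\infty)\), Donsker's theorem for triangular arrays applies. This proves
the first assertion.

For the second, use Proposition~\ref{prop:profile} with \(\beta>0\), and take
\(\delta\) small in terms of \(\lim t_n\). The empirical clock is
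\(\tau_n(u)=S_{\min}+\int_u^\infty\mu_n\). With \(z_n=1-v_n\), we have
\(\hat\mu_n\circ\tau_n=\mu_n\) and \(\hat z_n\circ\tau_n=z_n\) almost
everywhere below the top point.

\medskip\noindent\emph{The extreme points.}
Define \(U'<U\) by \(\mu(U')=n^{6\delta-1}\). With probability tending to
one, at most \(4n^{6\delta}\) points lie above \(U'\). By the gap rates, they
lie within \(K\delta\log n\) of \(U'\), with \(K\) independent of \(\delta\).
Since \(a_n(u)\le a_n(U')e^{5(u-U')}\), the expected number of row points
above \(U'\), given the column points, is at most
\[
 n\int_{U'}^\infty a_n\mu_n\le n^{K\delta-\nu}\longrightarrow0.
\]
We may thus assume that \(\kappa_n(U')=0\). Put \(\tau_*=n^{5\delta-1}\), so
that \(\tau_*<\tau_n(U')\). On \([0,\tau_*]\) we have \(\hat z_n=0\) and
\(\hat\mu_n\le2n^{6\delta-1}\). This interval contributes
\(O(n^{6\delta}\tau_*^\nu)=o(1)\) to \(\cR_n\).

\medskip\noindent\emph{A sharper bound for the row points.}
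For \(0\le u\le U\), write \(\kappa_n(u)=\int_u^Ua_n\eta_n+\mathcal M(u)\).
Given the column points, \(\mathcal M\) is a martingale running downward from
\(U\), with variance at most \(n^{-1}\int_u^Ua_n\mu_n\le Ka\mu/n\). Doob's
inequality at the integers and summation give, uniformly on \([0,U]\),
\[
 |\mathcal M|\le O_\Pp(n^{-1/2})\sqrt a\,\mu^{1/2-\delta}
 =O_\Pp(n^{-1/2})\sqrt a\,\mu W .
\]
By \eqref{eq:abs} and \eqref{eq:rel}, the same bound holds for
\(\int_u^U|a_n\eta_n-a\eta|\). It holds for \(\kappa(U)\) as well, because
\(\sqrt{a(U)}\le n^{-1/2}W(U)\). Dividing by \(\mu_n\) and using
\eqref{eq:rel} again, we find
\begin{equation}\label{eq:z}
 |z_n-z|\le O_\Pp(n^{-1/2})\sqrt a\,W\qquad\text{on }[0,U].
\end{equation}

\medskip\noindent\emph{The change of clock.}
For \(u\le U\),
\[
 |\tau_n(u)-\tau(u)|
 \le O_\Pp(1)\bigl\{n^{-1/2}(\mu W)(u_+)+n^{3\delta-1}\log n\bigr\}.
\]
The first term dominates when \(\tau(u)\ge\tau_*/2\). Hence each
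\(\tau\ge\tau_*\) can be written as \(\tau_n(u)=\tau(u^*)\), with \(u\le U\)
and \(|u-u^*|\le O_\Pp(n^{-1/2})W(u_+)=o_\Pp(1)\). To pass from \(u\) to
\(u^*\), use \eqref{eq:tails} on the positive half-line and \(|X'|\le KW\) on
the negative half-line. By \eqref{eq:abs}, \eqref{eq:rel} and \eqref{eq:z},
the integrand of \(\cR_n\) is then bounded by
\(O_\Pp(1)\tau^{-1-2\delta+\nu/2}\) on \([\tau_*,1]\), and by
\(O_\Pp(1)e^{-2\beta\tau}\) on \([1,\infty)\). Both bounds are integrable.
\end{proof}

\begin{proposition}[Moment generating function]\label{prop:mgf}
There is a positive continuous function \(A\) such that
\(Z_n(t)=\{A(t)+o(1)\}e^{n\psi(t)}\), locally uniformly on \((-4,1)\).
Moreover \(\psi(t)=\int_0^tc\).
\end{proposition}

\begin{proof}
By \eqref{eq:ratio}, for every \(L\),
\[
 \frac{Z_n(t)e^{-n\psi(t)}}{1-t}\,\Pp_t(|\cR_n|\le L)
 =\E_{\Q_t}[e^{t\cR_n};\,|\cR_n|\le L].
\]
Let \(n\to\infty\), and then let \(L\to\infty\) through continuity points. By
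Lemma~\ref{lem:tight}, the number \(A(t)=(1-t)\E e^{t\cR_\infty}\), taken at
\(\lim t_n\), is finite and is the limit of \(Z_n(t)e^{-n\psi(t)}\). As the
sequence \(t_n\) is arbitrary, \(A\) is continuous and the convergence is
locally uniform. Finally, \(n^{-1}(\log Z_n)'(t)=\E_tC_n=c(t)+o(1)\), by
Lemma~\ref{lem:moments} and the bound \(C_n\le H/n\).
\end{proof}

\subsection{The expansion without tilt}

Let \(t=0\). Then \(\Q_0=\Pp\), and
\[
 \hat\mu=1-e^{-\tau},\qquad \hat z=1-\frac\tau{e^\tau-1},\qquad
 c(0)=\zeta(2),\qquad g=\log(e^R-1)-\frac S{1-e^{-S}} .
\]
The variable \(g\) is centered and has all moments. The variable \(D\) has
the law of \(\int_S^R\dd\tau/\hat\mu\), so
\begin{equation}\label{eq:m2}
 m_2(0)=2\int_0^1\frac{\log p\,\log(1-p)}{p(1-p)}\dd p=4\zeta(3).
\end{equation}
Write \(g_i=g(S_i,R_i)\), and put
\[
 \xi_i=\1_{\{S_i\le\tau\}}-\hat\mu,\qquad
 \chi_i=\1_{\{R_i\le\tau\}}-\hat z\1_{\{S_i\le\tau\}},\qquad
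 h_{ij}=\int_0^\infty\frac{\xi_i\chi_j}{\hat\mu^2}\dd\tau .
\]
Appendix~\ref{app} shows that
\begin{equation}\label{eq:constants}
 \E g^2=\sigma^2,\qquad \E g^3+6\,\E[h_{12}g_1g_2]=\gamma .
\end{equation}

\begin{lemma}[Characteristic function]\label{lem:cf}
For exponential costs, all \(u\in\R\) and every \(\eps>0\),
\[
 \E e^{iu\sqrt n\{C_n-\zeta(2)\}}
 =e^{-\sigma^2u^2/2}\Bigl\{1+\frac{\gamma(iu)^3/6-iu}{\sqrt n}\Bigr\}
 +O\bigl(n^{-1+\eps}(1+|u|)^K\bigr),
\]
where \(K\) is an absolute constant.
\end{lemma}

\begin{proof}
Let \(\cU_n=n^{-1}\sum_{i\ne j}h_{ij}\). The kernel \(h_{12}\) is centered in
each argument, and it is square integrable by Minkowski's inequality. Thus
\(\cU_n\) is bounded in \(L^2\). We have the identity
\[
 \cR_n-\cU_n=\frac1n\sum_ih_{ii}
 -n\int_0^\infty\Bigl(\frac{\hat\mu_n}{\hat\mu}-1\Bigr)^2
 (\hat z_n-\hat z)\dd\tau .
\]
The variable \(h_{11}=\int(1-\hat\mu)\chi_1/\hat\mu^2\) is centered. It lies
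in \(L^p\) for \(p<2\), since \(\|\chi_1\|_p\le K(\hat\mu\hat z)^{1/p}\). By
the von Bahr--Esseen inequality, the first term is \(O(n^{-1/2+\eps})\) in
\(L^1\). For the second, use the binomial estimates
\[
 \E(|\hat z_n-\hat z|\mid N)\le\sqrt{\frac{\hat z}{N\vee1}},\qquad
 \E\frac{(N-n\hat\mu)^2}{\sqrt{N\vee1}}
 \le\frac{Kn\hat\mu\sqrt{1-\hat\mu}}{\sqrt{1+n\hat\mu}} .
\]
They bound its \(L^1\) norm by \(Kn^{-1/2}\log n\). Hence
\(\E|\cR_n-\cU_n|=O(n^{-1/2+\eps})\).

The rest is the usual calculation for a \(U\)-statistic \cite{BGZ}. Put
\(G_n=n^{-1/2}\sum g_i\). By \eqref{eq:decomp}, up to the permitted error,
the characteristic function of \(\sqrt n\{C_n^+-\zeta(2)\}\) is
\(\E e^{iuG_n}+iun^{-1/2}\E[\cU_ne^{iuG_n}]\). Taylor expansion gives
\[
 \E e^{iuG_n}=e^{-\sigma^2u^2/2}\Bigl\{1+\frac{(iu)^3\E g^3}{6\sqrt n}\Bigr\}
 +O\bigl(n^{-1}(1+|u|)^K\bigr)
\]
and
\begin{align*}
 \E[\cU_ne^{iuG_n}]
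 &=(n-1)\,\E\bigl[h_{12}(e^{iug_1/\sqrt n}-1)(e^{iug_2/\sqrt n}-1)\bigr]
   \bigl(\E e^{iug/\sqrt n}\bigr)^{n-2}\\
 &=(iu)^2e^{-\sigma^2u^2/2}\,\E[h_{12}g_1g_2]+O\bigl(n^{-1/2}(1+|u|)^K\bigr).
\end{align*}
Use \eqref{eq:constants}, and multiply by \(1-iu/\sqrt n\) to remove the
independent variable \(S_{\min}\).
\end{proof}

\begin{remark}[W\"astlund's third cumulant]\label{rem:cumulant}
Rosenthal's inequality bounds the \(L^3\) norm of the integrand of \(\cR_n\)
by \(K\hat z^{1/3}(1-\hat\mu)^{1/6}/\hat\mu\). Thus \(\cR_n\) is bounded in
\(L^3\), and \(\cR_n-\cU_n\to0\) in \(L^{3/2}\). Also \(\E\cR_n=0\) and
\(\E[G_n^2\cU_n]\to2\E[h_{12}g_1g_2]\). Cubing the centered form of
\eqref{eq:decomp} shows that, for exponential costs, the third cumulant of
\(C_n\) is asymptotic to \(\gamma/n^2\).
\end{remark}

\section{From exponential to regular costs}\label{sec:transfer}

Let \(F\) be regular. In this section \(C_n\) denotes the optimum for
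exponential costs and \(C_n^F\) the optimum for \(F\). By
Lemma~\ref{lem:chart}, the likelihood ratio of \((x,y,T)\) between the two
models is
\begin{equation}\label{eq:LT}
 \cL_T=\prod_{e\in\bar T}f(\theta_e)e^{\theta_e}
 \prod_{e\notin\bar T}\bar F(\theta_e)e^{(\theta_e)_+}.
\end{equation}
The likelihood ratio \(\cL\) of \((x,y)\) is the average of \(\cL_T\) over
the admissible trees.

\subsection{A polynomial bound and a coupling}

\begin{lemma}[Likelihood bound]\label{lem:likelihood}
One has \(\cL\le n^{2+KH/n}\).
\end{lemma}

\begin{proof}
Regularity gives \(f(\theta)e^\theta\le1+K\theta\), and the second product in
\eqref{eq:LT} is at most one. Bound the sum over trees by the sum over all
choices of a root and of one arc from each other vertex. This gives
\[
 \cL\le n^2\exp\Bigl\{K\sum_id_i+K\sum_i\frac{\Lambda(x_i)}{k_i}\Bigr\}.
\]
Order the \(x_i\) decreasingly. Then \(k_i\ge i\), and \(\Lambda(x_i)\) is
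increasing in \(i\). Chebyshev's sum inequality gives
\(\sum\Lambda(x_i)/i\le(H/n)\sum1/i\). Finally \(\sum d_i\le H/n\).
\end{proof}

Since \(\Gamma_\omega\) is a gamma density, it follows that
\begin{equation}\label{eq:radial}
 \sup_{h>0}h\,\Gamma_\omega(h)\cL(h\omega)
 +\int_0^\infty\Gamma_\omega(h)\cL(h\omega)\dd h\le n^K .
\end{equation}
For a large constant \(K_1\), the left side is at most \(e^{-n}\) when \(h\)
is restricted to the complement of \([n/K_1,K_1n]\). In particular, an event
determined by \((x,y)\) that is negligible for \(\Pp_t\) is also negligible
for \(\cL\dd\Pp_t\).

Couple the models by applying \(G(x)=F^{-1}(1-e^{-x})\) to each exponential
entry. Then \(G(x)\le x\), and \(G(x)=x-\vartheta x^2+O(x^3)\) near zero.

\begin{proposition}[Change of cost law]\label{prop:coupling}
Locally uniformly on \((-4,1)\),
\[
 \E e^{tnC_n^F}=\{A(t)e^{-t\vartheta m_2(t)}+o(1)\}e^{n\psi(t)} .
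\]
Under the untilted law, for every \(\eps>0\), w.o.p.
\begin{equation}\label{eq:shift}
 n(C_n-C_n^F)=4\vartheta\zeta(3)+O(n^{-1/2+\eps}).
\end{equation}
\end{proposition}

\begin{proof}
Let \(\cG\) and \(\cG^F\) be the events of Lemma~\ref{lem:moments} for the
two models, with \(\eps<1/10\). Evaluating each optimal matching in the other
model gives
\begin{equation}\label{eq:sandwich}
 \begin{aligned}
 n(C_n-C_n^F)&\ge\vartheta m_2(t)-Kn^{-1/2+\eps}&&\text{on }\cG,\\
 n(C_n-C_n^F)&\le\vartheta m_2(t)+Kn^{-1/2+\eps}&&\text{on }\cG^F.
 \end{aligned}
\end{equation}
Consider \(\Pp_t\) and the measure
\(\mathbb M_t=Z_n(t)^{-1}e^{tnC_n^F}\Pp\). Under \(\mathbb M_t\), the
potentials of the \(F\)-model have distribution \(\cL\dd\Pp_t\). Hence
\((\cG^F)^c\) is negligible for \(\mathbb M_t\), while \(\cG^c\) is
negligible for \(\Pp_t\). At \(t=0\), this and \eqref{eq:m2} prove
\eqref{eq:shift}.

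For general \(t\), we have \(0\le n(C_n-C_n^F)\le K\) on \(\cG^F\). Thus
\(\cG^F\setminus\cG\) is negligible for \(\mathbb M_t\). In the other
direction, \(\Pp_t(\cD>\log^2n)\to0\) by \eqref{eq:diam}. When
\(\cD\le\log^2n\), dual feasibility in the exponential model gives
\[
 G(Y_{ij})\ge G((\theta_{ij})_+)\ge(1-Kn^{-1}\log^2n)\,\theta_{ij}.
\]
Summing along any matching shows that \(n(C_n-C_n^F)\le K\log^2n\) on
\(\cG\cap\{\cD\le\log^2n\}\). On this event
\(\Pp_t\le e^{K\log^2n}\mathbb M_t\), so its intersection with \((\cG^F)^c\)
is negligible for \(\Pp_t\). The complement of \(\cG\cap\cG^F\) therefore has
mass \(o(1)\) for both measures. By \eqref{eq:sandwich}, the total mass of
\(\mathbb M_t\) is \(e^{-t\vartheta m_2(t)}+o(1)\). Now apply
Proposition~\ref{prop:mgf}.
\end{proof}

\subsection{Smoothing by dilation}

\begin{lemma}[A smooth main part]\label{lem:smooth}
Under the law tilted by \(e^{tnC_n^F}\), the density of
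\(\sqrt n\{C_n^F-c(t)\}\) is a sum \(\varphi^{(1)}+\varphi^{(2)}\) of
nonnegative functions with the following properties. For each \(j\), the
\(j\)-th derivative of \(\varphi^{(1)}\) is bounded in \(L^1\), uniformly in
\(n\). The integral of \(\varphi^{(2)}\) is negligible, and so is its
supremum over \(\{C_n^F\ge c_0\}\), for each \(c_0>0\).
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:coupling}, the tilted law of \((x,y,T)\) is
\(\cL_T\dd\Pp_t\) up to a factor bounded above and below. Call \(\omega\)
\emph{good} if \(\rho(\omega)\ge c(t)/(2K_1)\) and the configuration
\((x,y)=n\omega\) has diameter at most \(n^{-9/10}\). By
Lemma~\ref{lem:moments}, the shape is good w.o.p.\ under \(\Pp_t\). Let
\(\chi:(0,\infty)\to[0,1]\) be smooth, compactly supported, and equal to one
on \([1/K_1,K_1]\). Let \(\varphi^{(1)}\) be the contribution of good shapes,
weighted by \(\chi(H/n)\).

Given \(\omega\), the cost is \(\rho(\omega)H/n\). The contribution of
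\(\omega\) to the density of the cost at \(c\) is therefore
\(h\Gamma_\omega(h)\cL(h\omega)/c\), with \(h=nc/\rho(\omega)\). The claims
about \(\varphi^{(2)}\) follow from \eqref{eq:radial} and the sentence after
it.

Now fix a good shape and a tree, and let \(h/n\) lie in the support of
\(\chi\). Every \(\theta_e\) is linear in \(h\) and is \(O(n^{-9/10})\). The
logarithm of \eqref{eq:LT} consists of fewer than \(2n\) smooth terms
vanishing at \(\theta_e=0\), and at most \(n^2\) smooth terms vanishing there
to second order. Hence
\[
 |\partial_h^j\log\cL_T(h\omega)|\le K_jn^{1/5-j}\le K_jn^{-j/2}
 \qquad(j\ge1).
\]
If \(h_\omega\) is the mode of \(\Gamma_\omega\), then on the same range
\[
 |\partial_h^j\Gamma_\omega(h)|\le K_jn^{-(j+1)/2}e^{-(h-h_\omega)^2/(Kn)} .
\]
For \(|h-h_\omega|\le\sqrt n\), we have \(\chi(h/n)=1\) and
\(\Gamma_\omega(h)\ge n^{-1/2}/K\). It follows that the \(j\)-th derivative
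of \(\chi(h/n)\Gamma_\omega(h)\cL_T(h\omega)\) has \(L^1\) norm at most
\(K_jn^{-j/2}\) times the integral of that function. The standardized cost is
affine in \(h\), with slope of order \(n^{-1/2}\). Integrating over
\((\omega,T)\) proves the claim about \(\varphi^{(1)}\).
\end{proof}

\section{Completion of the proofs}\label{sec:completion}

We return to writing \(C_n\) for the optimum with cost law \(F\). Since the
optimal matching is almost surely unique,
\begin{equation}\label{eq:planted}
 p_n(c)=nc^{n-1}\,\E\Bigl[\prod_if(d_i);\ \text{the diagonal is optimal}\Bigr].
\end{equation}
Here the diagonal \(d\) is uniform on the simplex \(\{\sum d_i=c\}\), and the
other entries are independent with law \(F\). This version of the density
agrees with the one in Lemma~\ref{lem:smooth}, since both integrate the
density of Lemma~\ref{lem:chart} over the same slice.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
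Apply Lemma~\ref{lem:smooth} with \(t=0\). The Fourier transform of
\(\varphi^{(1)}\) is \(O(|u|^{-j})\) for every \(j\), so its integral over
\(|u|>n^\eps\) is \(O(1/n)\). For \(|u|\le n^\eps\), Lemma~\ref{lem:cf} and
\eqref{eq:shift} show that it equals
\[
 e^{-\sigma^2u^2/2}
 \Bigl\{1+\frac{\gamma(iu)^3/6-\{1+4\vartheta\zeta(3)\}iu}{\sqrt n}\Bigr\}
 +O(n^{-1+K\eps}).
\]
The function \(\varphi^{(2)}\) is uniformly negligible; for costs below
\(1/4\), use \eqref{eq:planted} and \(\prod f(d_i)\le e^{Kc}\). As \(\eps\)
is arbitrary, Fourier inversion gives the \(L^\infty\) estimate. Integrate it
over \(|x|\le n^\eps\). Both \(\varphi_n\) and
\((1+\mathsf P/\sqrt n)\varphi\) have integral one, so the mass of
\(\varphi_n\) outside this interval is \(O(n^{-1+2\eps})\). The \(L^1\)
estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
\emph{Costs at most \(1/4\).}
Let \(c=c_n\in(0,1/4]\) converge. In \eqref{eq:planted}, the product is
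bounded, and it equals \(e^{f'(0)c}+o(1)\) in probability. Call a directed
cycle of length \(k\ge2\) \emph{improving} if its \(k\) off-diagonal entries
have a smaller sum than its \(k\) diagonal entries. The diagonal is optimal
exactly when no cycle is improving.

The diagonal sum of a \(k\)-cycle is \(cB\), where \(B\) has the beta law
with parameters \(k\) and \(n-k\), and \(B=1\) if \(k=n\). A sum of \(k\)
costs is below \(x\) with probability at most \(e^{Kx}x^k/k!\), and this
probability is asymptotic to \(x^k/k!\) as \(x\downarrow0\). Moreover,
\[
 \frac{n(n-1)\cdots(n-k+1)}k\cdot\frac{\E(cB)^k}{k!}
 =\frac{c^k}{2k}\binom{2k}k\prod_{l<k}\frac{n-l}{n+l}.
\]
Thus the expected number of improving \(k\)-cycles is
\(\binom{2k}kc^k/(2k)+o(1)\) for fixed \(k\), and it is \(O(k^{-3/2})\)
uniformly in \(n\).

The numbers of improving cycles of fixed lengths are asymptotically
independent Poisson variables, by factorial moments. Indeed, the Dirichlet
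moments of vertex-disjoint cycles factor asymptotically. A union of distinct
cycles that are not disjoint has more arcs than vertices. If all of them are
improving, each arc costs at most the sum of the \(d_i\) over the union,
which is \(O(1/n)\) in every \(L^p\). Such unions therefore contribute
\(O(1/n)\). Up to \(o(1)\), the probability that no cycle is improving is
\[
 \exp\Bigl\{-\sum_{k\ge2}\frac{c^k}{2k}\binom{2k}k\Bigr\}
 =e^c\,\frac{1+\sqrt{1-4c}}2 .
\]
This proves \eqref{eq:below}.

\medskip\noindent\emph{Costs in the range of \(c(t)\).}
Apply Proposition~\ref{prop:coupling} at \(t\) and at \(t+u/\sqrt n\). Under
the tilted law, the moment generating function of \(\sqrt n\{C_n-c(t)\}\) is
\(e^{\psi''(t)u^2/2}+o(1)\). The Fourier transform of \(\varphi^{(1)}\) is
therefore \(e^{-\psi''(t)u^2/2}+o(1)\) for each \(u\). It is also bounded by
\(K/(1+u^2)\), which forces \(\psi''>0\). By dominated convergence and
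Lemma~\ref{lem:smooth}, the tilted density at zero is
\(\{2\pi\psi''(t)\}^{-1/2}+o(1)\). Undoing the tilt gives \eqref{eq:above} at
\(c=c(t)\), with
\[
 I(c(t))=tc(t)-\psi(t),\qquad
 \mathcal A(c(t))=\frac{A(t)e^{-t\vartheta m_2(t)}}{\sqrt{2\pi\psi''(t)}} .
\]
The stated properties of \(I\) and \(\mathcal A\) follow, since \(c=\psi'\)
is analytic, \(A(0)=1\), and \(\psi''(0)=\sigma^2\) by Lemma~\ref{lem:cf}.

\medskip\noindent\emph{The range is \((1/4,\infty)\).}
In the exponential model, the probability that all \(S_i\) precede all
\(R_j\) is \(n!/n^n\ge e^{-n}\). On this event \(\rho(\omega)=1\). Hence
\(\psi(t)\ge-1-2\log(1-t)\), and \(c(t)\to\infty\) as \(t\uparrow1\). At the
other end,
\[
 1=\int_\R b\mu=\int_\R r\mu+\lambda c(t)>\lambda c(t),
\]
so \(c_*=\lim_{t\downarrow-4}c(t)\le1/4\). If \(c_*<1/4\), both
\eqref{eq:above} and \eqref{eq:below} would hold on \((c_*,1/4)\). This is
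impossible, because their powers of \(n\) differ.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
We first bound the potentials by an expansion argument of the kind used in
\cite{Talagrand,FS}. Suppose only that \(F(x)\ge x/2\) near zero, and keep
the edges of cost at most \(L=n^{\eps-1}\). By a union bound, w.o.p.\ every
set of \(k\) rows or \(k\) columns has at least \(\min\{2k,3n/5\}\)
neighbors. Take any optimal matching and any optimal dual solution. A
neighbor \(j\) of a row with \(x_i\le u\) has \(y_j\le u+L\), and its partner
has \(x_j\le y_j\). By iteration, more than half of the column points lie
below \(\min x+KL\log n\). Symmetrically, more than half lie above
\(\max y-KL\log n\). Hence, w.o.p.,
\begin{equation}\label{eq:short}
 \max y-\min x\le n^{2\eps-1},
\end{equation}
and the same bound holds for every selected cost.

For \(\vartheta\in\R\), let \(F_\vartheta\) have hazard rate
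\(1+2\vartheta\min\{x,x_0\}\), where \(x_0>0\) is small enough to keep this
rate in \([1/2,2]\). Its coupling map is
\(G_\vartheta(x)=x-\vartheta x^2+O(x^3)\). On the event \eqref{eq:short}, its
likelihood ratio \eqref{eq:LT} is at most \(\exp(Kn^{4\eps})\). In the
exponential model, the event \(|n\sum d_i^2-4\zeta(3)|>n^{-1/4}\) has
probability \(O(\exp(-n^{\delta_0}))\) for some \(\delta_0>0\), by
Lemma~\ref{lem:moments}. Taking \(4\eps<\delta_0\) shows that it is
negligible for \(F_\vartheta\) too. As in \eqref{eq:sandwich}, the coupled
optima satisfy, w.o.p.,
\begin{equation}\label{eq:family}
 C_n^{F_\vartheta}=C_n^{\exp}-4\vartheta\zeta(3)/n+O(n^{-5/4}).
\end{equation}

If \(F(x)=x+O(x^2)\), its coupling map satisfies
\(G_{\vartheta_2}\le G\le G_{\vartheta_1}\) near zero for some
\(\vartheta_1<\vartheta_2\). By \eqref{eq:short}, w.o.p.\ all three optimal
matchings use only entries in this neighborhood. Then
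\(C_n^{F_{\vartheta_2}}\le C_n\le C_n^{F_{\vartheta_1}}\). The first
assertion follows from \eqref{eq:family} and Theorem~\ref{thm:local} for
exponential costs. Under the second hypothesis, \(\vartheta_1\) and
\(\vartheta_2\) may be taken arbitrarily close to \(\vartheta\), which gives
the second assertion.
\end{proof}

\appendix

\section{Calculation of the constants}\label{app}

We prove \eqref{eq:constants}. Put \(p=1-e^{-\tau}\), \(\bar p=1-p\),
\(\ell=-\log p\) and \(y=\tau-\ell=\log(e^\tau-1)\). Unmarked integrals are
with respect to \(\dd p\) on \((0,1)\). From
\[
 \int_\tau^\infty\log(e^R-1)e^{-R}\dd R=p\ell+\bar p\tau,\qquad
 \int_0^\tau\frac{S\dd S}{1-e^{-S}}=\frac{\tau^2}2+\Li(p),
\]
we obtain
\begin{align*}
 \E g^2&=\int\Bigl\{\tau y^2-\frac{2\tau(p\ell+\bar p\tau)}{p\bar p}
   +\frac{\tau^2}{p^2}\Bigr\},\\
 \E g^3&=\int\Bigl\{\tau y^3-3y^2\Bigl(\frac{\tau^2}2+\Li(p)\Bigr)
   +\frac{3\tau^2(p\ell+\bar p\tau)}{p^2\bar p}-\frac{\tau^3}{p^3}\Bigr\},\\
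 \E[h_{12}g_1g_2]&=\int\frac{\ell\tau-\bar p\tau-p\ell}{p^2}
   \Bigl\{\frac{\tau^2(\ell-1)}p+\frac{\tau^2}2-\frac{\ell\tau}{\bar p}
   +\Li(p)\Bigr\}.
\end{align*}
In the last line, the numerator is \(\E[g_1\xi_1]\), and the expression in
braces is \(\E[g_1\chi_1]/\bar p\).

Let \(e^k_{ij}=(i!\,j!)^{-1}\int\ell^i\tau^jp^{-k}\), with
\(e^k_{-1,j}=0\). Integrating the derivative of \(\bar pp^{1-k}\ell^i\tau^j\)
gives, for \(j\ge k\ge1\),
\[
 (k-1)e^k_{ij}+e^k_{i-1,j}
 =(k-2)e^{k-1}_{ij}+e^{k-1}_{i-1,j}+e^{k-1}_{i,j-1}.
\]
This recursion reduces all integrals below to \(e^0_{i0}=1\) and the
classical Euler sums
\[
 e^1_{i1}=\zeta(i+2),\quad e^1_{0j}=\zeta(j+1),\quad
 e^1_{12}=\frac{\zeta(4)}4,\quad
 e^1_{22}=e^1_{13}=\varsigma:=2\zeta(5)-\zeta(2)\zeta(3).
\]
The three terms of \(\E g^2\) are \(2\zeta(2)+2\zeta(3)\), \(-6\zeta(3)\) and
\(2\zeta(2)\). Their sum is \(\sigma^2\).

In the integrand of \(\E g^3+6\E[h_{12}g_1g_2]\), the coefficient of
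\(\Li(p)\) is the derivative of \(\Psi+6\Li(p)\), where
\[
 \Psi=-3(py^2-\tau^2+2\ell\tau)+\frac{6\bar p\tau(2-\ell)}p+12\ell .
\]
By parts, the dilogarithmic terms contribute \(3\zeta(2)^2-\int\Psi\tau/p\).
Remove the denominators \(\bar p\) by partial fractions and the symmetry
\((p,\ell)\leftrightarrow(\bar p,\tau)\). The total is then
\(3\zeta(2)^2=\frac{15}2\zeta(4)\) plus the following four integrals:
\begin{align*}
 \int\bigl(\tau y^3-\tfrac32\tau^2y^2+3\tau y^2\bigr)
 &=\tfrac92\zeta(4),\\
 \int\frac{6\ell\tau^2+9\ell^2\tau-12\ell^2\tau^2+12\tau^2-12\ell\tau}p
 &=12\zeta(3)+21\zeta(4)-48\varsigma,\\
 \int\frac{9\ell\tau^3-6\tau^3-12\ell^2\tau^2+18\ell\tau^2-12\tau^2}{p^2}
 &=-108\zeta(2)+78\zeta(3)+\tfrac{15}2\zeta(4),\\
 \int\frac{(6\ell^2-12\ell+5)\tau^3}{p^3}
 &=132\zeta(2)-138\zeta(3)-\tfrac{45}2\zeta(4)+72\varsigma .
\end{align*}
The sum is \(24\zeta(2)-48\zeta(3)+18\zeta(4)+24\varsigma=\gamma\).

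\begin{thebibliography}{99}\small

\bibitem{Aldous} D.~Aldous, The \(\zeta(2)\) limit in the random assignment
problem, \emph{Random Structures Algorithms} 18 (2001), 381--418.

\bibitem{BR} R.~R. Bahadur and R.~Ranga Rao, On deviations of the sample
mean, \emph{Ann. Math. Statist.} 31 (1960), 1015--1027.

\bibitem{BGZ} P.~J. Bickel, F.~G\"otze and W.~R. van Zwet, The Edgeworth
expansion for \(U\)-statistics of degree two, \emph{Ann. Statist.} 14 (1986),
1463--1484.

\bibitem{Bolthausen} E.~Bolthausen, Laplace approximations for sums of
independent random vectors, \emph{Probab. Theory Related Fields} 72 (1986),
305--318.

\bibitem{Cao} S.~Cao, Central limit theorems for combinatorial optimization
problems on sparse Erd\H{o}s--R\'enyi graphs, \emph{Ann. Appl. Probab.} 31
(2021); arXiv:1905.08366.

\bibitem{CDMS} S.~Caracciolo, M.~D'Achille, E.~M. Malatesta and G.~Sicuro,
Finite-size corrections in the random assignment problem, \emph{Phys. Rev. E}
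95 (2017), 052129.

\bibitem{FS} A.~Frieze and G.~B. Sorkin, The probabilistic relationship
between the assignment and asymmetric traveling salesman problems,
\emph{SIAM J. Comput.} 36 (2007), 1435--1452.

\bibitem{LW} S.~Linusson and J.~W\"astlund, A proof of Parisi's conjecture on
the random assignment problem, \emph{Probab. Theory Related Fields} 128
(2004), 419--440.

\bibitem{MPS} E.~M. Malatesta, G.~Parisi and G.~Sicuro, Fluctuations in the
random-link matching problem, \emph{Phys. Rev. E} 100 (2019), 032102.

\bibitem{MP} M.~M\'ezard and G.~Parisi, Replicas and optimization,
\emph{J. Physique Lett.} 46 (1985), 771--778.

\bibitem{MMX} M.~Moharrami, C.~Moore and J.~Xu, The planted matching problem:
phase transitions and exact results, \emph{Ann. Appl. Probab.} 31 (2021);
arXiv:1912.08880.

\bibitem{Mordant} G.~Mordant, A central limit theorem for the random
assignment problem, arXiv:2608.05123 (2026).

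\bibitem{NPS} C.~Nair, B.~Prabhakar and M.~Sharma, Proofs of the Parisi and
Coppersmith--Sorkin random assignment conjectures, \emph{Random Structures
Algorithms} 27 (2005), 413--444.

\bibitem{Palmer} K.~J. Palmer, Exponential dichotomies and transversal
homoclinic points, \emph{J. Differential Equations} 55 (1984), 225--256.

\bibitem{PR} G.~Parisi and M.~Rati\'eville, On the finite size corrections to
some random matching problems, \emph{Eur. Phys. J. B} 29 (2002), 457--468.

\bibitem{Talagrand} M.~Talagrand, Concentration of measure and isoperimetric
inequalities in product spaces, \emph{Publ. Math. IH\'ES} 81 (1995), 73--205.

\bibitem{W10} J.~W\"astlund, The mean field traveling salesman and related
problems, \emph{Acta Math.} 204 (2010), 91--150.

\bibitem{W26} J.~W\"astlund, Moment generating functions in combinatorial
optimization: Bipartite matching, arXiv:2602.07563 (2026).

\end{thebibliography}

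\end{document}
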